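# Bimodule categories and the phase diagram of mixed-state fixed points in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each unitary fusion category $\mathcal C$ gives a renormalization fixed point $\rho_{\mathcal C}$ among matrix product density operators, namely the boundary state of a string-net model. Which of these mixed states lie in the same phase has been an open problem. We solve it using Schur orthogonality for bimodule categories. A shallow circuit of local channels can turn $\rho_{\mathcal C}$ into $\rho_{\mathcal D}$ if and only if there is a unitary tensor functor $\mathcal D\to\mathcal C$. When there is none, we find the exact limit of the best fidelity at any sublinear depth. It is a ratio of Frobenius-Perron dimensions, and constant depth suffices to reach it. As applications, we show that the phases correspond to the fusion categories whose tensor endofunctors are all equivalences, and we obtain a sharp bound on the preparation of states with an anomalous symmetry.

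## I. Introduction

Two families of mixed states are placed in the same phase when each can be turned into the other by a shallow circuit of local channels [2, 4]. In one dimension, the natural candidates to represent the phases are the renormalization fixed points among matrix product density operators [3]. The main supply of such fixed points comes from the boundaries of two-dimensional topologically ordered states.

Ruiz-de-Alarcón, Garre-Rubio, Molnár and Pérez-García constructed these fixed points from $C^*$-weak Hopf algebras and set out to determine their phase diagram [4]. They proved that those coming from $C^*$-Hopf algebras are trivial. Lessa, Cheng and Wang showed that an anomalous strong group symmetry obstructs triviality [5]. Sun extended this obstruction to anomalous fusion category symmetries [6]. These results compare a fixed point with the trivial phase. To our knowledge, no criterion has been available that decides whether two nontrivial fixed points lie in the same phase.

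Bridgeman, Lootens and Verstraete showed that the associator of an invertible bimodule category obeys Schur orthogonality relations, and that orthogonality together with a dimension count detects invertibility [1]. We use this idea in a setting where no bimodule category is given. Orthogonality lets us extract one from a circuit, and a dimension count then measures how well the circuit performs.

### A. Central question

When can a shallow circuit turn one fixed point into another? If it cannot, how close can it get?

Call a $(\mathcal D,\mathcal C)$-bimodule category $\mathcal N$ *based* if it is generated by a simple object $n$ for which $c\mapsto n\triangleleft c$ is fully faithful. Normalize its Frobenius-Perron dimensions by $d_n=1$, and set
$$\kappa(\mathcal C,\mathcal D)=\max_{\mathcal N\text{ based}}\frac{\dim\mathcal C}{\dim\mathcal N},\qquad \dim\mathcal N=\sum_{x\in\operatorname{Irr}\mathcal N}d_x^2 .$$

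**Theorem 1.** *Let $\rho_{\mathcal C}$ and $\rho_{\mathcal D}$ be fixed points on a ring of $L$ sites, built from unitary fusion categories $\mathcal C,\mathcal D$ and any indecomposable module categories. Let $F_L(t)$ be the supremum of the fidelity between $\Lambda(\rho_{\mathcal C})$ and $\rho_{\mathcal D}$ over circuits $\Lambda$ of depth $t$. If $6\le t_L=o(L)$, then*
$$\lim_{L\to\infty}F_L(t_L)=\kappa(\mathcal C,\mathcal D).$$
*Moreover, $\kappa(\mathcal C,\mathcal D)=1$ if and only if there is a unitary tensor functor $\mathcal D\to\mathcal C$. In that case a circuit of depth 6 converts $\rho_{\mathcal C}$ to $\rho_{\mathcal D}$ exactly.*

#### Strategy

Pure gapped phases with a fusion category symmetry are described by module categories; see Ref. [9] for matrix product states and Ref. [10] for an operator algebraic approach. Pulling a strong symmetry back through a channel is a known technique, used in two dimensions in Refs. [7, 8]. Combining the two suggests purifying $\rho_{\mathcal C}$, letting $\mathcal D$ act on the output of the circuit, and letting $\mathcal C$ act on the purifying system. The result should be a bimodule category.

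The difficulty is that the output is not symmetric, even approximately, and that its bond dimension is unbounded. We study the transfer operators of the purified output, as in Ref. [12], with a symmetry line inserted. Schur orthogonality gives a Bessel inequality for these operators which does not depend on the bond dimension. In a limit, their slowly decaying modes form a based bimodule category. This last step borrows the construction of noncommutative and categorical Poisson boundaries [13–15].

### B. Overview

Section II defines the states and recalls the orthogonality relations. Section III builds a circuit from a bimodule category. Section IV proves the Bessel inequality, and Section V uses it to build a bimodule category from a sequence of circuits. Section VI gives two applications, and Section VII discusses the scope of the result. The appendices list notation and treat finite groups.

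## II. Preliminaries

All categories are finite, semisimple and unitary unless stated otherwise. Functors preserve $*$. Structure isomorphisms are unitary and are suppressed. Sums over objects run over simple objects, and sums over morphisms out of a simple object run over an orthonormal basis of isometries. We refer to Ref. [16] for background.

#### Fusion and module categories

We write $a^\vee$ for the dual of $a$, and normalize cups and caps so that a loop equals $d_a$. The unnormalized partial trace over a leftmost strand $a$ is $\operatorname{ptr}_a$.

For an indecomposable left $\mathcal C$-module category $\mathcal M$, we normalize $\sum_m d_m^2=\dim\mathcal C$. Its module endofunctors form the dual fusion category $\mathcal E$. We have $\dim\mathcal E=\dim\mathcal C$, and $\mathcal C$ is in turn the dual of $\mathcal E$. Module functors between different indecomposable module categories also have duals, dimensions and partial traces. We write $\operatorname{Nat}$ for natural transformations of module functors.

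A bar denotes complex conjugation. Duality identifies $\overline{\mathcal C}$ with $\mathcal C$ with the reversed tensor product. A $(\mathcal D,\mathcal C)$-bimodule category is therefore a left module category over
$$\mathcal G=\mathcal D\boxtimes\overline{\mathcal C}.$$

**Claim 1.** *A based bimodule category satisfies*
$$\frac1{\dim\mathcal D}\sum_{g\in\operatorname{Irr}\mathcal G}d_g\dim\mathcal N(g\triangleright n,n)=\frac{\dim\mathcal C}{\dim\mathcal N}\le1. \tag{1}$$
*The maximum defining $\kappa$ is attained. It equals 1 exactly when there is a unitary tensor functor $\mathcal D\to\mathcal C$.*

*Proof.* Put $w(x)=\sum_g d_g\dim\mathcal N(g\triangleright n,x)$. The element $\sum_g d_g\,g$ of the fusion ring absorbs any $h$ with a factor $d_h$, so $w(h\triangleright x)=d_hw(x)$. Hence $d_x=w(x)/w(n)$. Then $w(n)\dim\mathcal N=\sum_g d_g\,d_{g\triangleright n}=\dim\mathcal G$, which is the equality in Eq. (1).

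The simple objects $n\triangleleft c$ contribute $\dim\mathcal C$ to $\dim\mathcal N$, which gives the inequality. Based bimodules exist, for instance $\mathcal D\boxtimes\mathcal C$, and the left side of Eq. (1) can take only finitely many values below 1. So the maximum is attained.

The ratio equals 1 exactly when $\mathcal N$ is the regular right $\mathcal C$-module. The module endofunctors of that module form $\mathcal C$, so a commuting action of $\mathcal D$ is a tensor functor $\mathcal D\to\mathcal C$. ∎

#### Chains

Let $\mathcal K,\mathcal K'$ be module categories over a fusion category, possibly decomposable. A module functor $X:\mathcal K'\to\mathcal K$ defines a *site*, with Hilbert space
$$H(X)=\bigoplus_{m,m'}\mathcal K(m,Xm'),\qquad \langle f,f'\rangle=f^*f'.$$
We call $m$ and $m'$ the left and right labels. If $Y=X_1\cdots X_L$ is an endofunctor of $\mathcal K$, the *chain*
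$$\mathcal H(Y)=\bigoplus_m\mathcal K(m,Ym)$$
is the subspace of $H(X_1)\otimes\dots\otimes H(X_L)$ in which neighbouring labels agree around the ring.

A morphism $A:K\to YK$ defines a vector $[A]=\sum_m\sum_{u:m\to K}Y(u^*)\,A\,u$ in $\mathcal H(Y)$. For a second morphism $A':K'\to YK'$,$$\langle[A],[A']\rangle=\operatorname{tr}\big(x\mapsto A^*\,Y(x)\,A'\ \text{ on }\ \mathcal K(K',K)\big), \tag{2}$$
as one sees by evaluating the trace in the basis $uu'^*$.

Each object $g$ of the fusion category acts by $O_g[A]=[g\triangleright A]$. These are the matrix product operators whose tensors are bimodule associators [1, 11]. They do not depend on the starting point of the ring. They satisfy $O_gO_h=O_{g\otimes h}$, and Eq. (2) with Frobenius reciprocity gives $O_g^*=O_{g^\vee}$. Thus, for the fusion category $\mathcal C$,
$$P_{\mathcal C}=\frac1{\dim\mathcal C}\sum_c d_cO_c$$
is an orthogonal projection. We extend it by zero outside the chain, and call its range the *symmetric sector*. A natural transformation of module functors on consecutive sites acts locally and intertwines every $O_c$.

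#### Schur orthogonality

**Lemma 1** (Ref. [1]). *Let $\mathcal M$ be an indecomposable $\mathcal C$-module category with dual $\mathcal E$, and let $m,m'$ be simple. For simple $e\in\mathcal E$ and $y\in\mathcal M(m',em')$,*
$$\sum_c d_c\sum_{f:m\to c\triangleright m'}e(f^*)\,(c\triangleright y)\,f=\delta_{e,1}\,d_md_{m'}\,y. \tag{3}$$
*For simple $c\in\mathcal C$ and $x\in\mathcal M(c\triangleright m',m')$,*
$$\sum_e d_e\sum_{f:m\to em'}f^*\,e(x)\,(c\triangleright f)=\delta_{c,1}\,d_md_{m'}\,x. \tag{4}$$
*On the right, $y$ and $x$ are scalars whenever the Kronecker delta is nonzero.*

Eq. (3) is the orthogonality of matrix elements, Theorem 2 of Ref. [1], with one of the two irreducible representations trivial. Eq. (4) is its adjoint with $\mathcal C$ and $\mathcal E$ exchanged.

Decomposing an endofunctor $Y$ of $\mathcal M$ into simple ones, Eq. (3) gives
$$P_{\mathcal C}\,\mathcal H(Y)=\Big\{\sum_m d_m\,\eta_m:\ \eta\in\operatorname{Nat}(1,Y)\Big\}. \tag{5}$$

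We also need the standard invariance property of the weights $d_Y$, which is the categorical form of invariance of the Haar integral.

**Lemma 2.** *Consider functors between indecomposable module categories. Let $z_Z\in\operatorname{End}(ZW)$ be natural in $Z$. For any $Y'$,*
$$\sum_Y d_Y\operatorname{ptr}_Y(z_{YY'})=1_{Y'}\otimes\sum_Z d_Z\operatorname{ptr}_Z(z_Z),$$
*where $Y$ and $Z$ run over the simple functors with the appropriate source and target.*

*Proof.* Write $z_{YY'}=\sum_Z\sum_{u:Z\to YY'}(u\otimes1)z_Z(u^*\otimes1)$. Bending $Y$ and $Z$ turns $u$ into $\hat u:Y^\vee\to Y'Z^\vee$. The $\hat u$ are orthogonal, with $\hat u^*\hat u=d_Z/d_Y$. Therefore $\sum_{Y,u}d_Y\,\hat u\hat u^*=d_Z1_{Y'Z^\vee}$.

The partial trace of the term labelled by $Z,u$ is $\hat u\hat u^*\otimes z_Z$ with the strands $Z^\vee Z$ closed by a cap and a cup. Summing gives the result. ∎

Taking $z=1$ shows that $\sum_Yd_Y^2=\sum_Zd_Z^2$. All such sums thus equal the dimension of the fusion category.

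#### Fixed points and circuits

**Definition 1.** Given $\mathcal C$ and an indecomposable module category $\mathcal M$, let $X=\bigoplus_{e\in\operatorname{Irr}\mathcal E}e$. Let $Q$ act on $H(X)$ as $d_e/\dim\mathcal C$ on the summand $H(e)$. The *fixed point* on $L\ge3$ sites is
$$\rho_{\mathcal C}=\dim\mathcal C\cdot Q^{\otimes L}P_{\mathcal C}.$$

The two factors commute, and Eq. (5) shows that the trace is 1. The site space is the sum of the irreducible representations of the annular algebra of Ref. [1]. The state is the boundary state of the string-net tensor network of Ref. [11]. It is the fixed point of Ref. [4] for this weak Hopf algebra, with the boundary condition given by the regular element. The Hopf case is that in which $\mathcal M$ has one simple object.

A *circuit of depth $t$* has $t$ layers. Each layer is a product of channels acting on disjoint single sites or neighbouring pairs. The channels may change the site dimensions arbitrarily, and need not respect any symmetry, translation invariance or matching of labels.

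We use the fidelity $F(\tau,\rho)=\big(\operatorname{tr}\sqrt{\rho^{1/2}\tau\rho^{1/2}}\big)^2$. Since $\rho_{\mathcal D}$ is supported in the symmetric sector,
$$F(\tau,\rho_{\mathcal D})\le\operatorname{tr}(P_{\mathcal D}\tau). \tag{6}$$

## III. Circuits from bimodule categories

We first show that every state in a symmetric sector can be sent to the fixed point. The channel inserts a weighted cup on each bond. A related insertion maps between Morita equivalent string-nets in Ref. [17].

**Lemma 3.** *Let $\mathcal K$ be any $\mathcal D$-module category, with a module endofunctor $X$. Let $\rho_{\mathcal D}$ be the fixed point of an indecomposable $\mathcal D$-module category $\mathcal M'$. There is a circuit $\Theta$ of depth 3 such that every state $\sigma$ on $H(X)^{\otimes L}$ satisfies*
$$P_{\mathcal D}\,\Theta(\sigma)\,P_{\mathcal D}\ \ge\ \operatorname{tr}(P_{\mathcal D}\sigma)\,\rho_{\mathcal D}.$$
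*In particular, $F(\Theta(\sigma),\rho_{\mathcal D})\ge\operatorname{tr}(P_{\mathcal D}\sigma)$.*

*Proof.* Put $\Delta=\dim\mathcal D$. Let $\mathbf Y$ be the sum of all simple module functors $Y$ from $\mathcal M'$ to the indecomposable summands of $\mathcal K$. Then
$$\gamma=\sum_Y\sqrt{d_Y/\Delta}\ \operatorname{coev}_Y:\ 1_{\mathcal K}\to\mathbf Y\mathbf Y^\vee$$
is an isometry.

Each site prepares the vector $\gamma_m$, controlled on its right label $m$, and sends the register $H(\mathbf Y^\vee)$ to its right neighbour. Each site then checks that the labels of its three registers match. If they do not, it outputs a fixed state. If they do, it holds $H(\mathbf Y^\vee X\mathbf Y)$, and it applies the channel with Kraus operators $u^*$, where $u:e\to\mathbf Y^\vee X\mathbf Y$ and $e$ runs over the simple module endofunctors of $\mathcal M'$. This takes three layers.

Branches containing a mismatch contribute a positive operator. In all other branches the Kraus operators are natural transformations of module functors, so they intertwine the projections $P_{\mathcal D}$. It is therefore enough to prove $\Theta(\sigma)=\rho_{\mathcal D}$ for $\sigma$ supported in the symmetric sector.

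Take $z\in\operatorname{End}(e_1\cdots e_{L-1})$, acting on the first $L-1$ output sites and extended by zero to the other summands. Pulling it back through the Kraus operators $u^*$ gives its natural extension $\tilde z$ to $(\mathbf Y^\vee X\mathbf Y)^{L-1}$.

Consider the cup to the left of the first site. Its leg $\mathbf Y$ belongs to site $L$, where $\tilde z$ acts trivially. Compressing by this cup therefore applies $\sum_Y(d_Y/\Delta)\operatorname{ptr}_{Y^\vee}$ to $\tilde z$. By Lemma 2, the result is the identity on the remaining strands $X\mathbf Y$ of the first site, tensored with the natural extension of $(d_{e_1}/\Delta)\operatorname{ptr}_{e_1}z$. The next cup now has a leg on which the operator acts trivially, so the argument repeats. After $L-1$ steps we obtain
$$\operatorname{tr}(\Theta(\sigma)z)=\prod_{i<L}\frac{d_{e_i}}{\Delta}\cdot\operatorname{ptr}_{e_1\cdots e_{L-1}}(z). \tag{7}$$

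The state $\Theta(\sigma)$ lies in the symmetric sector and is block diagonal in $e_1,\dots,e_L$. By Eq. (5), its blocks act on
$$\operatorname{Nat}(1,e_1\cdots e_L)\cong\operatorname{Nat}(e_L^\vee,e_1\cdots e_{L-1}).$$
As $e_L$ varies, these are the irreducible modules of $\operatorname{End}(e_1\cdots e_{L-1})$, and the categorical trace weights them by $d_{e_L}$. So Eq. (7) forces each block to be the scalar $\Delta\prod_{i\le L}(d_{e_i}/\Delta)$. This is $\rho_{\mathcal D}$. ∎

**Lemma 4.** *For every $L\ge3$, some circuit of depth 6 converts $\rho_{\mathcal C}$ to $\rho_{\mathcal D}$ with fidelity at least $\kappa(\mathcal C,\mathcal D)$.*

*Proof.* By Lemma 3, three layers convert $\rho_{\mathcal C}$ exactly to the fixed point of the regular module $\mathcal M=\mathcal C$. For that module, $X=-\otimes\bigoplus_cc$.

Let $\mathcal N$ be a based bimodule category attaining $\kappa$. The functor $-\triangleleft\bigoplus_cc$ is a $\mathcal D$-module endofunctor of $\mathcal N$. The functor $m\mapsto n\triangleleft m$ embeds each site of the $\mathcal C$-chain isometrically in a site of this $\mathcal D$-chain.

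By Eq. (5), a unit vector in the support of the embedded state has the form
$$\xi=(\dim\mathcal C)^{-1/2}\sum_m d_m\,(1_{n\triangleleft m}\triangleleft\eta),$$
with $\eta:1\to(\bigoplus_cc)^{\otimes L}$ an isometry in $\mathcal C$. Compare it with the unit vector
$$\xi'=(\dim\mathcal N)^{-1/2}\sum_{x\in\operatorname{Irr}\mathcal N}d_x\,(1_x\triangleleft\eta).$$
Since $d_{b\triangleright x}=d_bd_x$, we have $O_b\xi'=d_b\xi'$ for all $b\in\mathcal D$. Hence
$$\|P_{\mathcal D}\xi\|^2\ge|\langle\xi',\xi\rangle|^2=\dim\mathcal C/\dim\mathcal N .$$
A second use of Lemma 3 finishes the proof. ∎

## IV. Schur orthogonality for transfer operators

We now turn to the upper bound. In this section, $b$ denotes a simple object of $\mathcal D$ and $c$ a simple object of $\overline{\mathcal C}$, both regarded as objects of $\mathcal G$. The simple objects of $\mathcal G$ are the products $g=cb$.

Let $\mathcal K$ be a $\mathcal G$-module category. Consider objects $K_0,\dots,K_k=K_0$, module endofunctors $X_i$, and isometries $A_i:K_{i-1}\to X_iK_i$. The *transfer operators* are
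$$T_i:\mathcal K(g\triangleright K_i,h\triangleright K_i)\to\mathcal K(g\triangleright K_{i-1},h\triangleright K_{i-1}),\qquad T_i(x)=(h\triangleright A_i)^*X_i(x)(g\triangleright A_i).$$
They are unital and completely positive. They commute with $f\triangleright-$ for $f\in\mathcal G$, and with composition by morphisms of $\mathcal G$. In particular they commute with bending of strands and with partial traces.

Write $B_i(g)=\mathcal K(g\triangleright K_i,K_i)$, and let $T_g$ be the restriction of $T_1\cdots T_k$ to $B_0(g)$. If $A$ is the composite of the $A_i$, Eq. (2) gives
$$\langle[A],O_g[A]\rangle=\operatorname{tr}T_g. \tag{8}$$

**Definition 2.** These data form an *orthogonal ring* of length $k$ if there are faithful states $\omega_i$ on $\operatorname{End}(K_i)$ such that
$$T_i(x)=\delta_{c,1}\,\omega_i(x)\,1\qquad\text{for all }c\in\operatorname{Irr}\overline{\mathcal C}\text{ and }x\in B_i(c). \tag{9}$$

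Merging consecutive steps preserves this property.

**Lemma 5.** *Let $\Lambda$ be a circuit of depth $t\ge1$, and suppose $k=\lfloor L/(4t+2)\rfloor\ge1$. There is an orthogonal ring of length $k$ with*
$$\operatorname{tr}\big(P_{\mathcal D}\Lambda(\rho_{\mathcal C})\big)\le\frac1{\dim\mathcal D}\sum_g d_g\operatorname{tr}T_g .$$

*Proof.* Let $(\mathcal M,X)$ and $(\mathcal M',X')$ define the input and output fixed points.

*Purification.* Put $K=\bigoplus_m\overline m\in\overline{\mathcal M}$, and define $a:K\to H(X)\otimes\overline XK$ by
$$a=\sum_{m,m',e}\ \sum_{f:m\to em'}\Big(\frac{d_e\,d_{m'}}{d_m\dim\mathcal C}\Big)^{1/2}\,|f\rangle\otimes\overline f .$$
For $x\in\overline{\mathcal M}(c\triangleright K,K)$, the vectors $|f\rangle$ select the diagonal blocks $x_m$ of $x$. The conjugate of Eq. (4) then gives
$$a^*\,(1\otimes\overline X(x))\,(c\triangleright a)=\delta_{c,1}\Big(\sum_m\frac{d_m^2\,x_m}{\dim\mathcal C}\Big)1_K. \tag{10}$$
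In particular $a$ is an isometry.

Close $L$ copies of $a$ into a ring. The factors $d_{m'}/d_m$ cancel, and we obtain the vectorization $\Psi\in\mathcal H(X^L)\otimes\overline{\mathcal H(X^L)}$ of $(Q^{\otimes L})^{1/2}$. We call the second factor the reference. The reduced state of $(1\otimes\overline P_{\mathcal C})\Psi$ on the first factor is $\rho_{\mathcal C}/\dim\mathcal C$.

*Light cones.* Choose $2k$ bonds, called cuts, at least $2t+1$ sites apart. The $j$th *zone* consists of the $t$ sites on each side of cut $j$. Consecutive zones are separated by a nonempty *gap*.

The gates that straddle cut $j$, together with their causal past, act inside zone $j$ and can be applied first. Dilate them to an isometry $W_j$ from the zone to $S_j\otimes R_j$. Here $R_j$ is the output to the right of the cut, and $S_j$ is the rest, including the environment.

The remaining gates act within the arcs between cuts. Dilate those between cuts $j-1$ and $j$ to an isometry $V_j$. Its inputs are $R_{j-1}$, the gap and $S_j$. Its outputs are the sites of the arc and an environment.

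*Labels.* The output labels need not match, so we repair them. Within each arc, measure whether all labels match, and replace the arc by a fixed matching state if they do not. Absorb this into $V_j$.

At each cut, insert a new site $H(1\oplus X')$, controlled on the two adjacent labels $\mu,\mu'$. Put it in a unit vector $r_{\mu\mu'}\in\mathcal M'(\mu,(1\oplus X')\mu')$, taking the identity of the summand $1$ when $\mu=\mu'$. Such vectors exist because $\mathcal M'$ is indecomposable.

The output now lies in a chain. Neither repair lowers the weight of the symmetric sector. Indeed, the projection onto the summand $1$ at all new sites commutes with $P_{\mathcal D}$, and its range is the original chain.

Let $\Omega$ be the vector obtained from $\Psi$ by these isometries. They do not act on the reference, so
$$\operatorname{tr}\big(P_{\mathcal D}\Lambda(\rho_{\mathcal C})\big)\le\dim\mathcal C\,\langle\Omega,(P_{\mathcal D}\otimes\overline P_{\mathcal C})\Omega\rangle=\frac1{\dim\mathcal D}\sum_gd_g\langle\Omega,O_g\Omega\rangle. \tag{11}$$

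*The ring.* We generate $\Omega$ in $2k$ steps, in the $\mathcal G$-module category $\mathcal K=\mathcal M'\boxtimes\overline{\mathcal M}$, using the objects
$$K_j=\bigoplus_\mu\mu\boxtimes(R_j\otimes K).$$
Step $j$ starts from $K_{j-1}$, with label $\mu$, and proceeds as follows.

1. Apply $a$ once for each site of the gap, and then once for each site of zone $j$.
2. Apply $W_j$, and then $V_j$.
3. Emit $r_{\mu\mu'}$, where $\mu'$ is the left label of the arc just produced.
4. Keep $R_j$ and $K$, and use the right label of the arc as the label of $K_j$.

This is an isometry $K_{j-1}\to X_jK_j$. The module functor $X_j$ describes the emitted output and reference sites, with the environment as a multiplicity space. Closing the ring gives $\Omega$, so Eqs. (8) and (11) give the stated inequality.

*Orthogonality.* Pull $x\in B_j(c)$ back through step $j$. The incoming label $\mu$ only selects the unit vectors $r_{\mu\mu'}$. The result therefore has the form $\bigoplus_\mu1_\mu\boxtimes y$, with $y$ independent of $\mu$.

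Now pull back through step $j-1$. The isometry $V_{j-1}$ and the new site cancel against their adjoints, because $y$ involves only $R_{j-1}$ and $K$. Pulling back through $W_{j-1}$ and the zone gives an element of $\overline{\mathcal M}(c\triangleright K,K)$. By Eq. (10), the first site of the gap that we meet sends this to zero if $c\ne1$, and to a scalar if $c=1$.

Merging the steps in pairs gives a ring of length $k$ satisfying Eq. (9), for some states $\omega_i$. If $s_i$ is the support of $\omega_i$, then $T_i(1-s_i)=0$, so $A_i=X_i(s_i)A_i$. Replacing each $K_i$ by the image of $s_i$ makes the states faithful and leaves $\Omega$ unchanged. ∎

For an orthogonal ring, $B_i(g)$ has two Hilbert space norms,
$$\|x\|_l^2=\omega_i(xx^*),\qquad\|x\|_r^2=\omega_i(\operatorname{ptr}_g(x^*x)).$$
Since $T_i(x)T_i(x)^*\le T_i(xx^*)=\omega_i(xx^*)1$, they compare with the operator norm as
$$\|T_ix\|_l\le\|T_ix\|\le\|x\|_l\le\|x\|. \tag{12}$$

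The antilinear bijection $J:B_i(g)\to B_i(g^\vee)$, defined by $Jx=(\operatorname{ev}_g\triangleright1)(g^\vee\triangleright x^*)$, satisfies
$$(Jx)(Jx)^*=\operatorname{ptr}_g(x^*x),\qquad \operatorname{ptr}_{g^\vee}\big((Jx)^*(Jx)\big)=xx^* .$$
It exchanges the two norms and commutes with the transfer operators.

The next lemma is the main estimate. It involves neither the objects $K_i$ nor the depth of the circuit.

**Lemma 6** (Bessel inequality). *In an orthogonal ring, let $h_i(g)$ be the squared Hilbert-Schmidt norm of $T_i:(B_i(g),\|\cdot\|_l)\to(B_{i-1}(g),\|\cdot\|_r)$. For every simple $b\in\mathcal D$,*
$$\sum_{c}d_c\,h_i(cb)\le d_b .$$
*The same bound holds with $l$ and $r$ exchanged.*

*Proof.* First let $z\in\mathcal K(c'\triangleright K_i,c\triangleright K_i)$. Bend $c$ down, decompose $c^\vee c'$ into simple objects, and apply Eq. (9). Only the unit summand survives, so $T_i(z)$ vanishes for $c\neq c'$ and is a scalar for $c=c'$. Taking the partial trace identifies the scalar:
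$$T_i(z)=\delta_{c,c'}\,d_c^{-1}\,\omega_i(\operatorname{ptr}_cz)\,1. \tag{13}$$

For each $c$, choose an $l$-orthonormal basis $x_{c\alpha}$ of $B_i(c^\vee b)$. Bend $c^\vee$ up to obtain $\tilde x_{c\alpha}:b\triangleright K_i\to c\triangleright K_i$, and put
$$v_{c\alpha}=X_i(\tilde x_{c\alpha}^*)\,(c\triangleright A_i):\ c\triangleright K_{i-1}\to X_i(b\triangleright K_i).$$
We have $\operatorname{ptr}_c(\tilde x_{c\alpha}\tilde x_{c\beta}^*)=x_{c\alpha}x_{c\beta}^*$. Eq. (13) therefore gives the orthogonality relation
$$v_{c\alpha}^*v_{c'\beta}=T_i(\tilde x_{c\alpha}\tilde x_{c'\beta}^*)=\delta_{c,c'}\,\delta_{\alpha,\beta}\,d_c^{-1}\,1 .$$
Hence $\sum_{c,\alpha}d_c\,v_{c\alpha}v_{c\alpha}^*\le1$.

Compress this inequality by the isometry $b\triangleright A_i$. Since $v_{c\alpha}^*(b\triangleright A_i)=T_i(\tilde x_{c\alpha})$, we find
$$\sum_{c,\alpha}d_c\,T_i(\tilde x_{c\alpha})^*\,T_i(\tilde x_{c\alpha})\le1_{b\triangleright K_{i-1}}.$$
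Applying $\omega_{i-1}\circ\operatorname{ptr}_b$ gives $\sum_{c,\alpha}d_c\|T_ix_{c\alpha}\|_r^2\le d_b$, which is the first bound. Conjugating by $J$ and replacing $b$ by $b^\vee$ gives the second. ∎

**Lemma 7.** *In an orthogonal ring of length $k\ge4$, the eigenvalues of the $T_g$, counted with algebraic multiplicity, satisfy $|\lambda|\le1$ and*
$$\sum_gd_g\sum_{\lambda\in\operatorname{spec}T_g}|\lambda|^{1/2}\le\dim\mathcal D .$$

*Proof.* The first bound follows from Eq. (12). For the second, merge steps until four remain, and give the four spaces $B_i(g)$ the norms $l,r,l,r$ in turn. The inequalities of Weyl and Horn [18] bound the eigenvalues of a product by the decreasingly ordered singular values $s_j$ of its factors:
$$\sum_\lambda|\lambda|^{1/2}\le\sum_j\prod_{i=1}^4s_j(T_i)^{1/2}\le\frac14\sum_{i=1}^4\sum_js_j(T_i)^2 .$$
Multiply by $d_g=d_bd_c$ and sum over $g$. Lemma 6 bounds the result by $\sum_bd_b^2$. ∎

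## V. Bimodule categories from circuits

We use the theorem of Choi and Effros [13]. If $E$ is a unital, completely positive idempotent map on a $C^*$-algebra, then its range is a $C^*$-algebra with the product $x\circ y=E(xy)$ and the original norm and involution.

**Lemma 8.** *For any sequence of orthogonal rings whose lengths tend to infinity,*
$$\limsup\ \frac1{\dim\mathcal D}\Big|\sum_gd_g\operatorname{tr}T_g\Big|\le\kappa(\mathcal C,\mathcal D).$$

*Proof.* Fix $0<\delta<1$. Let $n_g$ be the number of eigenvalues of $T_g$ of modulus at least $\delta$. By Lemma 7, the $n_g$ are bounded along the sequence, and
$$\Big|\sum_gd_g\operatorname{tr}T_g\Big|\le\sum_gd_gn_g+\sqrt\delta\,\dim\mathcal D. \tag{14}$$
Pass to a subsequence that realizes the upper limit and on which every $n_g$ is constant. We will construct a based bimodule category with
$$\dim\mathcal N(g\triangleright n,n)\ge n_g\quad\text{for all simple }g. \tag{15}$$
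Claim 1 then gives $\sum_gd_gn_g\le\kappa\dim\mathcal D$, and letting $\delta\to0$ in Eq. (14) proves the lemma.

*A stretch with little decay.* Let $U_k(g)\subset B_k(g)=B_0(g)$ be the sum of the generalized eigenspaces of these $n_g$ eigenvalues. Put $U_{i-1}(g)=T_iU_i(g)$. All these spaces have dimension $n_g$, and $U_0(g)=U_k(g)$.

Computing determinants in $l$-orthonormal bases, set
$$\epsilon_i=-\sum_g\log\big|\det\big(T_i:U_i(g)\to U_{i-1}(g)\big)\big| .$$
By Eq. (12), $\epsilon_i\ge0$. Also $\sum_i\epsilon_i\le\sum_gn_g\log(1/\delta)$, which is bounded. With $p=\lfloor\sqrt k\rfloor$, we can therefore choose $p$ consecutive steps whose $\epsilon_i$ have a sum tending to zero. Renumber them $1,\dots,p$.

Choose an $l$-orthonormal basis $x_p^\alpha$ of $U_p(g)$, and put $x^\alpha_{i-1}=T_ix^\alpha_i$. By Eq. (12), $\|x_i^\alpha\|\le1$ for $i<p$. A contraction whose determinant is close to 1 in modulus is close to an isometry. So the $l$-Gram matrix of the $x_0^\alpha$ tends to the identity.

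*The limit.* For fixed $i\ge0$ and objects $g,h\in\mathcal G$, let $\mathcal B_i(g,h)$ be the operator norm ultraproduct of the spaces $\mathcal K(g\triangleright K_i,h\triangleright K_i)$ along the sequence of rings. Each $\mathcal B_i$ is a $C^*$-category with the objects of $\mathcal G$ and with a left action of $\mathcal G$. Its morphism spaces may be infinite dimensional. The maps $T_i:\mathcal B_i\to\mathcal B_{i-1}$ retain all the properties listed in Section IV, including Eq. (9).

The product $T_iT_{i+1}T_{i+2}$ is compact on each morphism space. By bending and decomposing, it is enough to check this on $\mathcal B_{i+2}(g,1)$ with $g=cb$ simple. In each ring, Lemma 6 shows that $T_{i+1}T_{i+2}$ has trace norm at most $d_b$ for the $l$-norms. It is thus within $d_b/R$ of a map of rank at most $R$. By Eq. (12), the triple product has the same property for the operator norms. This passes to the ultraproduct, and $R$ is arbitrary.

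Let $\mathcal B$ be the $C^*$-category whose morphisms are bounded sequences $(x_i)_{i\ge0}$ with $x_i\in\mathcal B_i(g,h)$. Call a sequence *harmonic* if $x_{i-1}=T_ix_i$ for all $i\geq1$. Define
$$(Ex)_i=\lim_j\,T_{i+1}\cdots T_j\,x_j ,$$
where the limit is along a fixed free ultrafilter. It exists in norm, by compactness. The map $E$ is unital and completely positive. Its values are harmonic and it fixes harmonic sequences, so it is idempotent. It commutes with $f\triangleright-$ and with composition by morphisms of $\mathcal G$.

Apply the Choi-Effros theorem to the endomorphism algebras of direct sums of objects. It shows that the harmonic sequences form a $C^*$-category under $x\circ y=E(xy)$. The action of $\mathcal G$ preserves this product. Let $\mathcal N$ be the completion of this module category under subobjects, and let $n$ be the object given by the unit of $\mathcal G$. Then $n$ generates $\mathcal N$.

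*The limit is based.* By Eq. (9), harmonic sequences in $\mathcal B(1,1)$ are constant scalars, and those in $\mathcal B(c,1)$ vanish for $c\ne1$. Hence $n$ is simple. By Frobenius reciprocity, $c\mapsto c\triangleright n$ is fully faithful on $\overline{\mathcal C}$.

It remains to check that $\mathcal N$ is finite and semisimple. The space $\mathcal N(g\triangleright n,n)$ has the inner product $x\circ y^*\in\operatorname{End}(n)=\mathbb C$. An orthonormal family satisfies $\sum_\alpha x_\alpha^*\circ x_\alpha\le1$, so
$$\sum_\alpha\|Jx_\alpha\|^2=\sum_\alpha\operatorname{ptr}_g(x_\alpha^*\circ x_\alpha)\le d_g .$$
We recover $x^*$ from $Jx$ using a cup of norm $\sqrt{d_g}$, so $\|Jx_\alpha\|^2\ge1/d_g$. The family therefore has at most $d_g^2$ members. All morphism spaces are finite dimensional, and every simple object is a summand of $g\triangleright n$ for some simple $g$. Thus $\mathcal N$ is a based bimodule category.

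Finally, the vectors $x_i^\alpha$ define $n_g$ bounded harmonic sequences. They are linearly independent, because the Gram matrix of their zeroth terms tends to the identity and $\|\cdot\|\ge\|\cdot\|_l$. This proves Eq. (15). ∎

**Proof of Theorem 1.** Lemma 4 gives $F_L(t_L)\ge\kappa$. Conversely, take any circuits of depth $t_L=o(L)$. Lemma 5 produces orthogonal rings whose lengths tend to infinity. Eq. (6) and Lemma 8 then give $\limsup F_L(t_L)\le\kappa$.

The criterion for $\kappa=1$ is Claim 1. In that case the circuit of Lemma 4 has fidelity 1, so it is exact. ∎

## VI. Applications

### A. The phase diagram

Say that two fixed points are *in the same phase* if each can be converted to the other in depth $o(L)$ with fidelity tending to 1. By Theorem 1, we obtain the same relation if we demand exact conversion in depth 6. Every definition between these two extremes, such as polylogarithmic depth, also agrees.

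Call a unitary fusion category a *core* if all its unitary tensor endofunctors are equivalences. The name is borrowed from the theory of graph homomorphisms.

**Corollary 1.** *The fixed points $\rho_{\mathcal C}$ and $\rho_{\mathcal D}$ are in the same phase if and only if there are unitary tensor functors $\mathcal C\to\mathcal D$ and $\mathcal D\to\mathcal C$. Each phase contains exactly one core, up to unitary tensor equivalence.*

*Proof.* The first statement is Theorem 1.

Among the fusion subcategories of $\mathcal C$ that receive a tensor functor from $\mathcal C$, choose $\mathcal C_0$ of least dimension. It is in the phase of $\mathcal C$. By minimality, the image of any tensor endofunctor of $\mathcal C_0$ generates $\mathcal C_0$. A surjective tensor functor between fusion categories of equal dimension is an equivalence [16, Section 6.3], so $\mathcal C_0$ is a core.

If two cores admit functors in both directions, both composites are equivalences. The functors are then equivalences too. ∎

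The trivial phase has core $\mathbf{Vec}$, and consists of the categories with a unitary fiber functor. This recovers the two known directions [4, 6].

The phase of the boundary state is not governed by Morita equivalence, which governs the bulk. The categories $\mathbf{Vec}_G$ are all in the trivial phase, although they fall into infinitely many Morita classes. In the other direction, $\mathbf{Vec}_{\mathbb Z_4}$ is Morita equivalent to $\mathbf{Vec}^\omega_{\mathbb Z_2\times\mathbb Z_2}$ for a nontrivial class $\omega$ [19]. The latter has no fiber functor, so the two lie in different phases.

Stacking also behaves differently from the pure case. If $\mathcal C$ has a unitary braiding, its tensor product is a tensor functor $\mathcal C\boxtimes\mathcal C\to\mathcal C$. A circuit of depth 6 then turns $\rho_{\mathcal C}$ into $\rho_{\mathcal C}\otimes\rho_{\mathcal C}$ exactly.

### B. Preparing states with an anomalous symmetry

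Taking $\mathcal C=\mathbf{Vec}$ gives a sharp quantitative form of the obstruction in Refs. [5, 6].

**Corollary 2.** *Fix any $\mathcal D$-module category and a module endofunctor $X$. Let $\sigma_L$ be states on $H(X)^{\otimes L}$, prepared from product states in depth $o(L)$. Then*
$$\limsup_{L\to\infty}\operatorname{tr}(P_{\mathcal D}\sigma_L)\le\max_{\mathcal M,\ m\in\operatorname{Irr}\mathcal M}\frac{d_m^2}{\dim\mathcal D},$$
*where $\mathcal M$ runs over the indecomposable $\mathcal D$-module categories. On the chains of Definition 1, the bound is attained in constant depth.*

*Proof.* A based $(\mathcal D,\mathbf{Vec})$-bimodule category is an indecomposable module category with a chosen simple object. So the right side is $\kappa(\mathbf{Vec},\mathcal D)$. Compose the preparation with the circuit of Lemma 3, and apply Theorem 1. Lemma 4 and Eq. (6) give sharpness. ∎

The Fibonacci category has only its regular module category. With $\varphi$ the golden ratio, the best fidelity with which its boundary state can be prepared in sublinear depth therefore tends to
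$$\frac{\varphi^2}{1+\varphi^2}=\frac{5+\sqrt5}{10}\approx0.724 .$$

## VII. Remarks

The upper bound concerns $\operatorname{tr}(P_{\mathcal D}\Lambda(\rho_{\mathcal C}))$, which is linear in $\Lambda$. It therefore holds for random mixtures of circuits too. It does not apply to circuits with measurements and global classical communication, which can prepare anomalous fixed points [6].

Lemma 8 is proved by a limiting argument. It identifies the limit of the fidelity, but gives no rate of convergence in $L/t$.

The classification covers the string-net boundary states of Definition 1, for every unitary fusion category and indecomposable module category. We have not treated other boundary conditions for the same tensors, or fixed points that do not come from a weak Hopf algebra. In two dimensions, Refs. [7, 8] suggest an analogous statement with braided functors between premodular categories, which we leave open.

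## References

[1] J. C. Bridgeman, L. Lootens and F. Verstraete, *Invertible bimodule categories and generalized Schur orthogonality*, Commun. Math. Phys. 402 (2023), arXiv:2211.01947.

[2] A. Coser and D. Pérez-García, *Classification of phases for mixed states via fast dissipative evolution*, Quantum 3, 174 (2019).

[3] J. I. Cirac, D. Pérez-García, N. Schuch and F. Verstraete, *Matrix product density operators: renormalization fixed points and boundary theories*, Ann. Phys. 378, 100 (2017).

[4] A. Ruiz-de-Alarcón, J. Garre-Rubio, A. Molnár and D. Pérez-García, *Matrix product operator algebras II: phases of matter for 1D mixed states*, Lett. Math. Phys. 114 (2024), arXiv:2204.06295.

[5] L. A. Lessa, M. Cheng and C. Wang, *Mixed-state quantum anomaly and multipartite entanglement*, Phys. Rev. X 15, 011069 (2025).

[6] X.-Q. Sun, *Anomalous matrix product operator symmetries and 1D mixed-state phases*, arXiv:2504.16985.

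[7] T. D. Ellison and M. Cheng, *Toward a classification of mixed-state topological orders in two dimensions*, PRX Quantum 6, 010315 (2025).

[8] R. Sohal and A. Prem, *Noisy approach to intrinsically mixed-state topological order*, PRX Quantum 6, 010313 (2025).

[9] J. Garre-Rubio, L. Lootens and A. Molnár, *Classifying phases protected by matrix product operator symmetries using matrix product states*, Quantum 7, 927 (2023).

[10] Y. Ma, G. Yue and T. Lan, *Bulk-boundary correspondence of (1+1)D symmetric gapped phases*, arXiv:2606.19137.

[11] L. Lootens, J. Fuchs, J. Haegeman, C. Schweigert and F. Verstraete, *Matrix product operator symmetries and intertwiners in string-nets with domain walls*, SciPost Phys. 10, 053 (2021).

[12] M. Fannes, B. Nachtergaele and R. F. Werner, *Finitely correlated states on quantum spin chains*, Commun. Math. Phys. 144, 443 (1992).

[13] M.-D. Choi and E. G. Effros, *Injectivity and operator spaces*, J. Funct. Anal. 24, 156 (1977).

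[14] M. Izumi, *Non-commutative Poisson boundaries and compact quantum group actions*, Adv. Math. 169, 1 (2002).

[15] S. Neshveyev and M. Yamashita, *Poisson boundaries of monoidal categories*, Ann. Sci. Éc. Norm. Supér. 50, 927 (2017).

[16] P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, *Tensor Categories* (AMS, 2015).

[17] L. Lootens, B. Vancraeynest-De Cuiper, N. Schuch and F. Verstraete, *Mapping between Morita-equivalent string-net states with a constant depth quantum circuit*, Phys. Rev. B 105, 085130 (2022).

[18] R. Bhatia, *Matrix Analysis* (Springer, 1997), Chapters II and III.

[19] D. Naidu, *Categorical Morita equivalence for group-theoretical categories*, Commun. Algebra 35, 3544 (2007).

## Appendix A: Notation

| Symbol | Meaning |
|---|---|
| $\mathcal C,\ \mathcal D$ | Symmetry categories of the input and the target |
| $\mathcal G$ | $\mathcal D\boxtimes\overline{\mathcal C}$ |
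| $\mathcal M,\ \mathcal M'$ | Module categories defining the two fixed points |
| $\mathcal N,\ n$ | Based bimodule category and its generator |
| $H(X),\ \mathcal H(Y)$ | Site space and chain |
| $O_g,\ P_{\mathcal C}$ | Symmetry operator and projection onto the symmetric sector |
| $B_i(g)$ | $\mathcal K(g\triangleright K_i,K_i)$ |
| $T_i,\ T_g$ | Transfer operator of one step, and of the whole ring on $B_0(g)$ |

## Appendix B: Example: $\mathbf{Vec}_G^\omega$

Let $\mathcal C=\mathbf{Vec}_G^\omega$ and $\mathcal D=\mathbf{Vec}_H^\psi$. The stabilizer of a simple object in a bimodule category is a subgroup of $H\times G$ on which $\psi\,\omega^{-1}$ is cohomologically trivial, and every such subgroup occurs [16].

The bimodule is based exactly when the stabilizer of $n$ meets $G$ trivially. It is then the graph of a homomorphism $f:H_0\to G$ on a subgroup $H_0\le H$. Eq. (1) gives
$$\kappa(\mathbf{Vec}_G^\omega,\mathbf{Vec}_H^\psi)=\max\Big\{\frac1{[H:H_0]}:\ f:H_0\to G,\ \ f^*[\omega]=[\psi|_{H_0}]\Big\}.$$

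For $G=H=\mathbb Z_p$ with $p$ prime, multiplication by $u$ acts on $H^3(\mathbb Z_p,U(1))\cong\mathbb Z_p$ as multiplication by $u^2$. So $\kappa=1$ if $[\psi]=u^2[\omega]$ for some $u\in\mathbb Z_p$, and $\kappa=1/p$ otherwise.

For odd $p$, these categories fall into three phases: the trivial class, the nonzero squares and the nonsquares. Neither nontrivial phase can be reached from the other. For $p=2$ there is one nontrivial phase, the boundary of the double semion model, and the best fidelity of preparing it from a product state tends to $1/2$.
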